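\documentclass[11pt]{amsart}
\usepackage[left=2.5cm,right=2.5cm,top=3.5cm]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amsfonts,amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\numberwithin{equation}{subsection}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\def\IA{\mathbb{A}}
\def\IQ{\mathbb{Q}}
\def\IR{\mathbb{R}}
\def\IZ{\mathbb{Z}}
\def\OO{\mathcal{O}}
\def\XX{\mathcal{X}}
\def\FF{\mathcal{F}}
\def\pf{\mathfrak{p}}
\def\qf{\mathfrak{q}}
\def\GL{\mathrm{GL}}
\def\PGL{\mathrm{PGL}}
\def\SL{\mathrm{SL}}
\def\Sp{\mathrm{Sp}}
\def\Mp{\mathrm{Mp}}
\def\Sym{\mathrm{Sym}}
\def\Mat{\mathrm{Mat}}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
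\DeclareMathOperator{\adj}{adj}

\title[The local--global principle for Fourier coefficients]{The local--global principle for Fourier coefficients of cusp forms on symplectic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that a cuspidal representation of $\Sp_{2n}$ over a number field, with $n$ odd, has a nonzero Fourier coefficient at a nondegenerate symmetric matrix $T$ if and only if it has one locally at every place. The same holds for genuine representations of $\Mp_{2n}$ with $n$ even. No genericity, temperedness or ramification hypothesis is needed. The proof first produces a coefficient of corank at most one modulo every unramified prime, and then moves it into the class of $T$ by changing a single Whittaker coefficient on $\SL_2$. In the opposite parity the principle fails for every $n$. We also deduce a Lehmer-type nonvanishing theorem for Siegel cusp forms of odd degree at least three.
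\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Given a number field $F$ and a cuspidal representation $\pi$ of $\Sp_{2n}(\IA)$, or of its double cover $\Mp_{2n}(\IA)$, every symmetric $n\times n$ matrix $T$ over $F$ defines a Fourier coefficient on $\pi$ along the unipotent radical $U$ of the Siegel parabolic. We say that $T$ \emph{occurs in $\pi$} if this coefficient is not identically zero. The condition depends only on the quadratic space defined by $T$, and a basic problem is to determine which spaces occur.

There is an obvious necessary condition. Each local component $\pi_v$ must carry a nonzero functional transforming under $U(F_v)$ by the character attached to $T$, in which case we say that $T$ \emph{occurs in $\pi_v$}. The \emph{local--global principle} asserts that, for nondegenerate $T$, this condition is sufficient. For $n=1$ its validity depends on the group. It holds for $\SL_2$, by \cite{LL} and \cite{Ra}. It fails for $\Mp_2$, where a central $L$-value gives a further obstruction \cite{Wa80,Wa91}.

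For $n\ge2$, it is known that some nondegenerate $T$ occurs \cite{Li92}, and approximation arguments control the class of $T$ at finitely many places. A rational class, however, is cut out by conditions at all places at once. Our main result prescribes this class.

\begin{thm}\label{THM:main}
Let $\pi$ be an irreducible cuspidal representation of $\Sp_{2n}(\IA)$ with $n$ odd, or an irreducible genuine cuspidal representation of $\Mp_{2n}(\IA)$ with $n$ even. Then a nondegenerate $T\in\Sym_n(F)$ occurs in $\pi$ if and only if it occurs in $\pi_v$ for every place $v$.
\end{thm}

The proof starts from a coefficient $T_0$ which is equivalent to $T$ at a finite set $S$ of bad places. We first modify $T_0$, one row at a time, until it has corank at most one modulo every prime outside $S$. The mechanism is local: a spherical vector for a Jacobi group cannot have all of its Fourier coefficients of small rank. After a change of basis, the leading $(n-1)\times(n-1)$ block $R$ of $T_0$ then has prime determinant. The Fourier--Jacobi coefficient of index $R$ is a function on $\Mp_2$, which descends to $\SL_2$ exactly under our parity hypothesis. Finally, quadratic reciprocity shows that a single change of Whittaker character on $\SL_2$ removes every unwanted prime from $T_0$.

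The parity hypothesis cannot be dropped for any $n$. The following is a consequence of the work of Ikeda--Yamana \cite{IY} and Waldspurger.

\begin{thm}\label{THM:failure}
Let $F=\IQ$. For every even $n$ there is an irreducible cuspidal representation $\pi$ of $\Sp_{2n}(\IA)$, and for every odd $n$ a genuine one of $\Mp_{2n}(\IA)$, such that $T=\diag(1,\dots,1,61)$ occurs in every $\pi_v$ but does not occur in $\pi$.
\end{thm}

Together, these theorems decide for which of the groups $\Sp_{2n}$ and $\Mp_{2n}$ the principle holds in general. We do not classify the representations for which it fails in the opposite parity. For classical modular forms, Theorem \ref{THM:main} has the following consequence.

\begin{thm}\label{THM:Siegel}
Let $n\ge3$ be odd, and let $\FF$ be a nonzero Siegel cusp form for $\Sp_{2n}(\IZ)$, of scalar or vector weight. Suppose that $\FF$ is a Hecke eigenform whose Satake parameters all have absolute value one. Then every positive definite $T\in\Sym_n(\IQ)$ is equivalent over $\IQ$ to a matrix $T'$ with $a(\FF,T')\neq0$.
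\end{thm}

For $n=1$ and $\FF=\Delta$, the same conclusion is equivalent to Lehmer's conjecture that $\tau(p)\neq0$ for all primes $p$.

\subsection{Relation to other work}

The study of the set of matrices occurring in an automorphic representation goes back to Howe \cite{Ho}, to whom the density argument of Section \ref{ssec:localize} is essentially due. Li proved that cusp forms are nonsingular \cite{Li92}, and that those supported on a single nondegenerate class are theta series \cite{Li89}. Restrictions on the quadratic forms attached to maximal nilpotent orbits were obtained by Jiang--Liu \cite{JL}. For the gap between local models and global coefficients see the survey \cite{GS}, and for the local condition at finite places see \cite{De}. We are not aware of a published result which prescribes the class of $T$ for an arbitrary cuspidal representation when $n\ge2$.

The closest earlier work concerns holomorphic forms. Saha \cite{Sa} proved that Siegel cusp forms of degree two and level one have nonzero fundamental Fourier coefficients. B\"ocherer--Das \cite{BD} extended this to all degrees, and obtained prime discriminants in odd degree. Further levels and weights are treated in \cite{AD,Was,PD}. The passage to elliptic modular forms through a Fourier--Jacobi coefficient of size $n-1$, and the observation that these have integral weight when $n$ is odd, are central to \cite{BD}, and we use the adelic version of both. These results produce infinitely many classes, but do not reach a class given in advance.

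Finally, the group-theoretic step in Proposition \ref{prop:local} is the one familiar from Ihara's lemma and Atkin--Lehner theory. An analogous statement for classical Jacobi forms appears in \cite{SZ}.

\section{Preliminaries}

\subsection{Symplectic and metaplectic groups}

Let $F$ be a number field, with ad\`ele ring $\IA$, and fix a nontrivial character $\psi$ of $F\backslash\IA$. For an algebraic group $H$ we write $[H]=H(F)\backslash H(\IA)$. The Siegel parabolic $P=MU$ of $\Sp_{2n}$ is generated by
\[
m(a)=\begin{pmatrix}a&0\\0&{}^ta^{-1}\end{pmatrix},\qquad u(b)=\begin{pmatrix}1&b\\0&1\end{pmatrix},\qquad a\in\GL_n,\quad b\in\Sym_n.
\]
For $r\le n$, we regard $\Sp_{2r}$ as the subgroup acting on the last $r$ coordinates and their duals. We put $T[a]={}^taTa$, and call the upper left $k\times k$ block of $T$ its \emph{leading $k$-block}.

We treat both groups at once by working on $\Mp_{2n}(\IA)$, denoting inverse images by a tilde. A function or representation has \emph{parity} $\epsilon\in\IZ/2$ if the nontrivial element of the kernel of the covering acts by $(-1)^\epsilon$. The hypothesis of Theorem \ref{THM:main} is thus that $n+\epsilon$ is odd.

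The cover restricts to the metaplectic cover of $\Sp_{2r}$. It splits uniquely over $\Sp_{2n}(F)$, over unipotent subgroups, and over $K_\pf=\Sp_{2n}(\OO_\pf)$ for $\pf\nmid2$; see \cite[Chapter 2]{MVW}. These splittings are compatible with each other, and we omit them from the notation.

\subsection{Fourier coefficients}

By an irreducible cuspidal representation $\pi$ we mean the space of smooth vectors in an irreducible closed subspace of the cuspidal spectrum. At archimedean places, $\pi_v$ also denotes the space of smooth vectors, and functionals on it are required to be continuous. For $T\in\Sym_n(F)$, put $\psi_T(u(b))=\psi(\tr Tb)$ and
\[
\varphi_T(g)=\int_{[U]}\varphi(ug)\psi_T(u)^{-1}\,du,\qquad\varphi\in\pi.
\]
For $\gamma\in\GL_n(F)$ we have
\begin{equation}\label{eq:conj}
\varphi_{T[\gamma]}(g)=\varphi_T(m(\gamma)g).
\end{equation}
Given a Schwartz--Bruhat function $f$ on $U(F_v)$, write $\hat f(Y)=\int f(u)\psi_Y(u)\,du$ for $Y\in\Sym_n(F_v)$, and $(f*\varphi)(g)=\int f(u)\varphi(gu)\,du$. If $g\in\widetilde P(\IA)$ has Levi component $m(a)$, then
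\begin{equation}\label{eq:cutoff}
(f*\varphi)_T(g)=\hat f(T[a_v])\,\varphi_T(g).
\end{equation}

\subsection{Jacobi groups and the Weil representation}\label{ssec:Jacobi}

Let $0\le k<n$ and $r=n-k$. Let $N_k$ be the unipotent radical of the standard parabolic with Levi subgroup $\GL_k\times\Sp_{2r}$. It is generated by the elements
\[
w(x)=m\begin{pmatrix}1&x\\0&1\end{pmatrix},\qquad x\in\Mat_{k\times r},
\]
and by those $u(b)$ for which the lower right $r\times r$ block of $b$ vanishes. The \emph{Jacobi group} $J_k=N_k\rtimes\Sp_{2r}$ contains $U$. The subgroup $Z_k\subset U$, where $b$ is supported in its leading $k$-block, is central in $J_k$.

A matrix $R\in\Sym_k(F)$ defines a character $\psi_R$ of $[Z_k]$. The corresponding coefficient
\begin{equation}\label{eq:FJ}
\varphi^R(g)=\int_{[Z_k]}\varphi(zg)\psi_R(z)^{-1}\,dz=\sum_{T_1}\varphi_{T_1}(g)
\end{equation}
is left invariant under $J_k(F)$. Here $T_1$ runs over the symmetric matrices with leading $k$-block $R$. For $k=0$ we have $J_0=\Sp_{2n}$ and $\varphi^R=\varphi$.

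When $R$ is nondegenerate, $\widetilde J_k$ has a Weil representation $\omega_R$ on the Schwartz--Bruhat space of $\Mat_{k\times r}$, both locally and globally; see \cite{Ik,MVW}. It has parity $k$, and its restriction to $N_k$ is the irreducible representation with central character $\psi_R$. It satisfies
\begin{equation}\label{eq:Weil}
\omega_R(w(x_0))\Phi(x)=\Phi(x+x_0),\qquad\omega_R(u)\Phi(x)=\psi_{R[(1\;x)]}(u)\,\Phi(x)\quad\text{for }u\in U,
\end{equation}
where $(1\;x)$ is a $k\times n$ matrix. Suppose that $\pf\nmid2$, that $\psi_\pf$ has conductor $\OO_\pf$, and that $R\in\GL_k(\OO_\pf)$. Then the vectors fixed by $N_k(\OO_\pf)$ are the multiples of the characteristic function $\Phi^0$ of $\Mat_{k\times r}(\OO_\pf)$, and $\Phi^0$ is fixed by $J_k(\OO_\pf)$.

\section{Whittaker coefficients on \texorpdfstring{$\SL_2$}{SL(2)}}

In this section $n=1$, so that Fourier coefficients are indexed by $t\in F$. We begin with two known facts.

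\begin{prop}[\cite{LL,Ra}]\label{prop:SL2}
Let $\sigma$ be an irreducible cuspidal representation of $\SL_2(\IA)$. If $t\in F^\times$ occurs in every $\sigma_v$, then it occurs in $\sigma$.
\end{prop}
\begin{proof}
The cuspidal spectrum of $\SL_2$ is multiplicity free by \cite[Theorem 4.1.1]{Ra}. Together with \cite{LL}, this shows that $\sigma$ lies in the space of restrictions of the functions in some cuspidal representation $\Pi$ of $\GL_2(\IA)$. Since $\Pi$ is globally generic, $t$ occurs in some irreducible summand $\sigma'$ of that space. By uniqueness of Whittaker models, $t$ occurs in only one constituent of $\Pi_v|_{\SL_2(F_v)}$. Hence $\sigma'\cong\sigma$, and so $\sigma'=\sigma$.
\end{proof}

\begin{lem}\label{lem:spherical}
Suppose $\psi_\pf$ has conductor $\OO_\pf$. Let $\sigma$ be an infinite-dimensional irreducible representation of $\SL_2(F_\pf)$ with a nonzero vector fixed by $\SL_2(\OO_\pf)$. Then every $t\in\OO_\pf^\times$ occurs in $\sigma$.
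\end{lem}
\begin{proof}
Every unramified principal series of $\SL_2(F_\pf)$ extends to one of $\GL_2(F_\pf)$. It follows that $\sigma$ is generated by the spherical vector of an irreducible unramified representation of $\GL_2(F_\pf)$. The latter is infinite-dimensional, hence generic, and its spherical Whittaker function for $\psi_t$ is nonzero at the identity.
\end{proof}

Fourier--Jacobi coefficients of cusp forms need not be cuspidal, so we require a version of these facts for arbitrary $h\in L^2([\SL_2])$. The map $h\mapsto h_t$ is continuous with values in $L^2_{\rm loc}(\SL_2(\IA))$. Its kernel $H_t$ is therefore a closed invariant subspace.

\begin{prop}\label{prop:transfer}
Let $S'$ be a finite set of places, containing the archimedean ones, outside which $\psi_\pf$ has conductor $\OO_\pf$. Let $c,c'\in F^\times$ be such that $c/c'$ is a square in $F_v$ for all $v\in S'$, and $c'$ is a unit outside $S'$. Suppose $h\in L^2([\SL_2])$ is fixed by $\SL_2(\OO_\pf)$ for all $\pf\notin S'$. If $h_c\neq0$, then $h_{c'}\neq0$.
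\end{prop}
\begin{proof}
The space $L^2([\SL_2])$ is the sum of the cuspidal spectrum, the constants and the continuous spectrum $L^2_{\rm cont}$; see \cite{MW}. The last of these is the direct integral of the principal series $I(\chi)$, over unitary id\`ele class characters $\chi$ modulo inversion. These representations are pairwise inequivalent, and irreducible for almost all $\chi$. Thus the whole space is multiplicity free, and $H_{c'}$ is the sum of its intersections with the constants, with $L^2_{\rm cont}$, and with the irreducible cuspidal subspaces.

We claim that $H_{c'}\cap L^2_{\rm cont}=0$. Otherwise this intersection contains the direct integral over a bounded set $Y$ of positive measure in some line $\{\chi_0|\cdot|^{is}\}$. Choose a flat section $f_\chi$ for which the coefficient $W(\chi)=E(f_\chi)_{c'}(1)$ of the Eisenstein series is not identically zero. This is possible because $W$ is a product of Jacquet integrals and the inverse of a partial Hecke $L$-function. As $W$ is analytic, the wave packet $\int_Y\overline{W(\chi)}E(f_\chi)\,d\chi$ is a continuous function in $H_{c'}$ whose $c'$-coefficient at the identity is $\int_Y|W|^2>0$. This contradiction proves the claim.

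Now suppose that $h_c\neq0$ and $h\in H_{c'}$. By the claim, $h$ is the sum of a constant and of its projections to cuspidal representations contained in $H_{c'}$. Hence there is such a representation $\sigma$ in which $c$ occurs and to which $h$ projects nontrivially. For $v\in S'$, conjugation by the diagonal torus shows that $c'$ occurs in $\sigma_v$. For $\pf\notin S'$, the component $\sigma_\pf$ is spherical and infinite-dimensional, so $c'$ occurs in it by Lemma \ref{lem:spherical}. By Proposition \ref{prop:SL2}, $c'$ occurs in $\sigma$, contradicting $\sigma\subset H_{c'}$.
\end{proof}

\section{Fourier coefficients of corank one}\label{sec:corank}

Throughout this section $\pi$ is an irreducible cuspidal representation of either parity, and $T\in\Sym_n(F)$ is nondegenerate and occurs in every $\pi_v$.

Fix a finite set $S$ of places, containing those above $2$ and $\infty$, such that the ring $\OO_S$ of $S$-integers is principal. We also require, for all $\pf\notin S$, that $\psi_\pf$ has conductor $\OO_\pf$, that $\pi_\pf$ has a nonzero $K_\pf$-fixed vector, and that $T\in\GL_n(\OO_\pf)$. Put
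\[
\IA_S=\prod_{v\in S}F_v\times\prod_{\pf\notin S}\OO_\pf,\qquad K^S=\prod_{\pf\notin S}K_\pf.
\]
For $v\in S$, let $\Omega_v\subset\Sym_n(F_v)$ be the $\GL_n(F_v)$-orbit of $T$, which is open.

\begin{dfn}
Let $\XX$ be the set of $T_0\in\Sym_n(F)$ such that $T_0\in\Omega_v$ for all $v\in S$, and $\varphi_{T_0}(1)\neq0$ for some $\varphi\in\pi^{K^S}$.
\end{dfn}

Invariance of $\varphi$ under $U(\OO_\pf)$ gives $\XX\subset\Sym_n(\OO_S)$. The space $\pi^{K^S}$ is stable under $\widetilde P(\IA_S)$, so $\XX$ is stable under $\GL_n(\OO_S)$ by \eqref{eq:conj}.

\subsection{Localizing Fourier coefficients}\label{ssec:localize}

Put $Q_k=J_k\cap P$.

\begin{lem}\label{lem:density}
The set $J_k(F)Q_k(\IA_S)$ is dense in $J_k(\IA)$.
\end{lem}
\begin{proof}
The quotient $J_k/Q_k$ is the Lagrangian Grassmannian of $\Sp_{2r}$. It is smooth, projective and rational, so its rational points are dense in its adelic points. Since $J_k(F)$ acts transitively on the rational points, $J_k(F)Q_k(\IA)$ is dense in $J_k(\IA)$. Moreover, $Q_k$ is an extension of $\GL_r$ by a unipotent group and $\OO_S$ is principal, so $Q_k(\IA)=Q_k(F)Q_k(\IA_S)$.
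\end{proof}

For $\pf\notin S$, let $e_{\pf,k}$ be the function on $U(F_\pf)$ whose Fourier transform is the characteristic function of
\[
\{Y\in\Sym_n(\OO_\pf)\mid\rank(Y\bmod\pf)\ge k\}.
\]
The characters of the finite group $U(\pf^{-1}\OO_\pf)/U(\OO_\pf)$ are indexed by $\Sym_n(\OO_\pf/\pf)$. On vectors fixed by $U(\OO_\pf)$, the function $e_{\pf,k}$ acts as the projection to the characters of rank at least $k$.

\begin{lem}\label{lem:extract}
Let $\varphi\in\pi^{K^S}$, let $R\in\Sym_k(F)$, and let $B$ be a finite set of primes outside $S$. For $v\in S$, let $f_v$ be such that $\hat f_v\in C_c^\infty(\Omega_v)$. Let $\varphi'$ be obtained from $\varphi$ by applying all the $f_v$, and the $e_{\pf,k}$ for $\pf\in B$. If $(\varphi')^R$ is nonzero on $\widetilde J_k(\IA)$, then some $T_1\in\XX$ has leading $k$-block $R$ and has rank at least $k$ modulo every $\pf\in B$.
\end{lem}
\begin{proof}
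By Lemma \ref{lem:density} we have $(\varphi')^R(q)\neq0$ for some $q\in\widetilde Q_k(\IA_S)$. By \eqref{eq:FJ}, $\varphi'_{T_1}(q)\neq0$ for some $T_1$ with leading $k$-block $R$. The Levi component of $q$ is $m(a)$ with $a\in\GL_n(\IA_S)$. By \eqref{eq:cutoff}, we have $\varphi_{T_1}(q)\neq0$, the matrix $T_1[a_v]$ lies in $\Omega_v$ for $v\in S$, and $T_1[a_\pf]$ is integral of rank at least $k$ modulo $\pf$ for $\pf\in B$. The last two conditions are invariant under $\GL_n(\IA_S)$, so they hold for $T_1$. Translating $\varphi$ by $q$ shows that $T_1\in\XX$.
\end{proof}

\begin{lem}\label{lem:nonempty}
The set $\XX$ is nonempty.
\end{lem}
\begin{proof}
For $v\in S$, choose a $\psi_T$-equivariant functional $\ell_v$ on $\pi_v$ and a vector $\xi_v$ with $\ell_v(\xi_v)\neq0$. Choose $f_v$ with $\hat f_v\in C_c^\infty(\Omega_v)$ and $\hat f_v(T)=1$. Then $\ell_v(f_v*\xi_v)=\ell_v(\xi_v)$, so $f_v*\xi_v\neq0$. Let $\varphi$ be the tensor product of the $\xi_v$ with spherical vectors outside $S$, and apply Lemma \ref{lem:extract} with $k=0$ and $B=\emptyset$.
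\end{proof}

\subsection{Raising the rank at a prime}

The following purely local statement is the main ingredient.

\begin{prop}\label{prop:local}
Let $\pf\notin S$ and $1\le k<n$. Let $R\in\Sym_k(\OO_\pf)$ be nondegenerate, of rank $k-1$ modulo $\pf$. Let $V$ be a smooth representation of $\widetilde J_k(F_\pf)$ on which $Z_k(F_\pf)$ acts by $\psi_R$. If $\xi\in V$ is nonzero and fixed by $J_k(\OO_\pf)$, then $e_{\pf,k}*\xi\neq0$.
\end{prop}
\begin{proof}
After conjugating by $\GL_k(\OO_\pf)$, we may assume that $R=\diag(R_1,d)$, with $R_1\in\GL_{k-1}(\OO_\pf)$ and $d\neq0$. The coordinates $b_{ik}$ of $Z_k$ with $i<k$ then act trivially. The quotient of $N_k$ by these coordinates is a direct product $N'\times N''$. Here $N'$ is the group $N_{k-1}$ of the symplectic group obtained by deleting the $k$-th coordinate, and $N''$ is the Heisenberg group $N_1$ of $\Sp_{2(r+1)}$.

Apply the Stone--von Neumann theorem \cite[Chapter 2]{MVW} to $N'$. We obtain
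\[
V\cong\omega_{R_1}\otimes V',
\]
where $V'$ is a smooth representation of $N''(F_\pf)\rtimes\Mp_{2r}(F_\pf)$ with central character $\psi_d$, and $\Mp_{2r}(F_\pf)$ acts diagonally. Since $R_1$ is unimodular, Section \ref{ssec:Jacobi} gives $\xi=\Phi^0\otimes\xi'$, where $\xi'\neq0$ is fixed by $N''(\OO_\pf)\rtimes\Sp_{2r}(\OO_\pf)$.

Let $U''$ be the Siegel unipotent radical of $\Sp_{2(r+1)}$. Decompose $\xi'=\sum\xi'_{Y}$ into eigenvectors for $U''(\pf^{-1}\OO_\pf)$, indexed by $Y\in\Sym_{r+1}(\OO_\pf/\pf)$. Similarly, write $\Phi^0=\sum\Phi_x$ as the sum of the characteristic functions of the residue classes $x$ modulo $\pf$. By \eqref{eq:Weil}, the group $U(\pf^{-1}\OO_\pf)$ acts on $\Phi_x\otimes\xi'_Y$ by the character
\[
\begin{pmatrix}R_1&0\\0&Y\end{pmatrix}\left[\begin{pmatrix}1&(0\;x)\\0&1\end{pmatrix}\right]\bmod\pf,
\]
which has rank $k-1+\rank Y$. Hence $e_{\pf,k}*\xi=\Phi^0\otimes\sum_{Y\neq0}\xi'_Y$.

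Suppose that this vanishes, so that $\xi'$ is fixed by $U''(\pf^{-1}\OO_\pf)$. Let $\varpi$ be a uniformizer, and consider the subgroup $\SL_2$ attached to the last coordinate. The stabilizer of $\xi'$ contains $\SL_2(\OO_\pf)$ and $\left(\begin{smallmatrix}1&\varpi^{-1}\\0&1\end{smallmatrix}\right)$. By the Cartan decomposition, it contains a lift of $\diag(\varpi^{-1},\varpi)$. It also contains the elements
\[
m(1+sE_{kn}),\qquad u\big(s'(E_{kn}+E_{nk})\big)
\]
of $N''$ for all $s,s'\in\OO_\pf$, where $E_{ij}$ denotes a matrix unit. Conjugating by powers of the diagonal element, we find that it contains them for all $s,s'\in F_\pf$. Their commutator is $u(2ss'E_{kk})$, which acts by $\psi_\pf(2dss')$. This contradicts $d\neq0$.
\end{proof}

\subsection{Coefficients with a prime minor}

\begin{prop}\label{prop:corank}
Some $T_0\in\XX$ has rank at least $n-1$ modulo every $\pf\notin S$.
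\end{prop}
\begin{proof}
We show, by induction on $k=0,\dots,n-1$, that there is $T_0\in\XX$ satisfying the following conditions.
\begin{enumerate}[(i)]
\item The leading $k$-block of $T_0$ is nondegenerate, and has rank at least $k-1$ modulo every $\pf\notin S$.
\item The matrix $T_0$ has rank at least $k$ modulo every $\pf\notin S$.
\end{enumerate}
The case $k=0$ is Lemma \ref{lem:nonempty}. Suppose that $k\ge1$ and that $T_0$ satisfies both conditions for $k-1$. By Lemma \ref{lem:block}, after a change of basis in $\GL_n(\OO_S)$ it satisfies (i) for $k$. Let $R$ be its leading $k$-block, and let $B$ be the finite set of primes outside $S$ dividing $\det R$.

Choose $\varphi\in\pi^{K^S}$ with $\varphi_{T_0}(1)\neq0$. For $v\in S$, choose $f_v$ with $\hat f_v\in C_c^\infty(\Omega_v)$ and $\hat f_v(T_0)=1$, and let $\varphi''$ be the result of applying all the $f_v$ to $\varphi$. Then $\varphi''_{T_0}(1)\neq0$ by \eqref{eq:cutoff}. Hence $(\varphi'')^R$ restricts to a nonzero function on $\widetilde J_k(\IA)$. Under right translation, this function transforms by $\psi_R$ under $Z_k(\IA)$, and is fixed by $J_k(\OO_\pf)$ for all $\pf\notin S$.

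By Proposition \ref{prop:local}, it remains nonzero when we apply $e_{\pf,k}$ for one $\pf\in B$. This operation preserves invariance at all other primes, so we may apply it for each $\pf\in B$ in turn. Lemma \ref{lem:extract} now gives $T_1\in\XX$ with leading $k$-block $R$ and of rank at least $k$ modulo every $\pf\in B$. At the other primes outside $S$, the block $R$ already has rank $k$. Thus $T_1$ satisfies (i) and (ii).
\end{proof}

\begin{prop}\label{prop:primeminor}
Let $n\ge2$. There is $T_0\in\XX$ whose leading $(n-1)$-block $R$ satisfies $(\det R)\OO_S=\qf$, for a prime $\qf$ not dividing $\det T_0$.
\end{prop}
\begin{proof}
Combine Proposition \ref{prop:corank} with Lemma \ref{lem:Weber}.
\end{proof}

\section{The local--global principle}

\subsection{A reciprocity computation}

We keep the notation of Section \ref{sec:corank}, and assume $n\ge2$. Fix $T_0$, $R$ and $\qf$ as in Proposition \ref{prop:primeminor}, and put
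\[
S'=S\cup\{\qf\},\qquad c=\frac{\det T_0}{\det R},\qquad c'=\frac{\det T}{\det R}.
\]
Then $c'$ is a unit outside $S'$, and $T_0$ is equivalent over $F$ to $\diag(R,c)$.

\begin{lem}\label{lem:reciprocity}
The matrix $T'=\diag(R,c')$ is equivalent to $T$ over $F$, and $\delta=c/c'$ is a square in $F_v$ for every $v\in S'$.
\end{lem}
\begin{proof}
For a diagonal form, write $s_v=\prod_{i<j}(a_i,a_j)_v$ for its Hasse invariant. This is trivial for unimodular forms at odd primes.

Let $v\in S$. Since $T_0\in\Omega_v$, the element $\delta=\det T_0/\det T$ is a square in $F_v$, and $T'\cong T_0\cong T$ over $F_v$. At primes outside $S'$, both $T'$ and $T$ are unimodular. Thus $s_v(T')=s_v(T)$ for all $v\neq\qf$, and the product formula gives the same equality at $\qf$. As $\det T'=\det T$, and the two forms agree at the archimedean places, the Hasse--Minkowski theorem shows that $T'\cong T$ over $F$.

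Both $T_0$ and $T$ are unimodular at $\qf$, so that
\[
1=s_\qf(T_0)=s_\qf(T')\,(\det R,\delta)_\qf=(\det R,\delta)_\qf.
\]
Here $\det R$ is a uniformizer and $\delta$ is a unit at $\qf$. Hence $\delta$ is a square in $F_\qf$.
\end{proof}

\subsection{The local--global principle for cuspidal representations}

We can now prove Theorem \ref{THM:main}.

\begin{thm}\label{thm:main}
Let $\pi$ be an irreducible cuspidal representation of parity $\epsilon$, with $n+\epsilon$ odd. A nondegenerate $T\in\Sym_n(F)$ occurs in $\pi$ if and only if it occurs in every $\pi_v$.
\end{thm}
\begin{proof}
If $T$ occurs in $\pi$, then $\varphi\mapsto\varphi_T(1)$ is nonzero on some pure tensor, and so gives the required functional on each $\pi_v$. For the converse, the case $n=1$ is Proposition \ref{prop:SL2}. Assume $n\ge2$, and use the notation above.

Choose $\varphi\in\pi^{K^S}$ with $\varphi_{T_0}(1)\neq0$. Completing the square gives
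\[
T_0=\diag(R,c)\left[\begin{pmatrix}1&x_0\\0&1\end{pmatrix}\right],
\]
where $x_0\in F^{n-1}$ is integral outside $S'$. By \eqref{eq:conj},
\begin{equation}\label{eq:start}
\varphi_{\diag(R,c)}(w(x_0))\neq0.
\end{equation}
Take $\Phi=\Phi_{S'}\otimes\bigotimes_{\pf\notin S'}\Phi^0$ in the Schwartz--Bruhat space of $\IA^{n-1}$. Its theta function $\theta(j)=\sum_{x\in F^{n-1}}\omega_R(j)\Phi(x)$ on $\widetilde J_{n-1}(\IA)$ is left invariant under $J_{n-1}(F)$. Define
\[
h(g)=\int_{[N_{n-1}]}\varphi(\nu g)\,\overline{\theta(\nu g)}\,d\nu,\qquad g\in\Mp_2(\IA).
\]
This function has parity $\epsilon+n-1$, which is even, so it descends to $[\SL_2]$. It is fixed by $\SL_2(\OO_\pf)$ for $\pf\notin S'$, since $R$ is unimodular at these primes.

Moreover, $h$ is bounded, and so square integrable. Indeed, let $\nu$ range over a compact set, and let $g$ range over a Siegel set with toral component $\diag(y,y^{-1})$. Then $(\nu g)^{-1}$ contracts the rational vector $e_1\wedge\dots\wedge e_n$ by a factor comparable to $|y|^{-1}$. The rapid decrease of cusp forms \cite[I.2]{MW} shows that $\varphi(\nu g)$ decays faster than any power of $|y|$, while $\theta(\nu g)$ grows at most polynomially.

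By \eqref{eq:Weil}, we have $\theta(j)=\sum_x\omega_R(w(x)j)\Phi(0)$, and evaluation at $0$ transforms under $U(\IA)$ by $\psi_{\diag(R,0)}$. Unfolding this sum gives, for $t\in F$,
\begin{equation}\label{eq:unfold}
h_t(g)=\int_{\IA^{n-1}}\varphi_{\diag(R,t)}(w(x)g)\,\overline{\omega_R(g)\Phi(x)}\,dx.
\end{equation}
For $g=1$, this reduces to an integral over $\prod_{v\in S'}F_v^{n-1}$ against $\overline{\Phi_{S'}}$. By \eqref{eq:start} and continuity, we may choose $\Phi_{S'}$ so that $h_c(1)\neq0$.

Lemma \ref{lem:reciprocity} shows that Proposition \ref{prop:transfer} applies, and so $h_{c'}\neq0$. By \eqref{eq:unfold}, the matrix $\diag(R,c')$ occurs in $\pi$. It is equivalent to $T$ over $F$, so $T$ occurs in $\pi$.
\end{proof}

\begin{rem}
The proof uses the local hypothesis only at the places in $S$, and shows that $\varphi_T\neq0$ for some $\varphi$ which is spherical outside $S$.
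\end{rem}

\subsection{Siegel modular forms of odd degree}

For the rest of this section $F=\IQ$, and $\psi$ is the standard character, with $\psi_\infty(x)=e^{2\pi ix}$.

\begin{lem}\label{lem:tempered}
Let $n\ge3$, and let $\pi_p$ be an irreducible spherical representation of $\Sp_{2n}(\IQ_p)$ whose Satake parameters have absolute value one. Then every nondegenerate $T$ occurs in $\pi_p$.
\end{lem}
\begin{proof}
The representation $\pi_p$ is the spherical summand of a principal series $I(\chi_1,\dots,\chi_n)$, with the $\chi_i$ unitary and unramified. By \cite{Ke}, this has $2^d$ irreducible summands, where $d$ is the number of distinct characters of order two among the $\chi_i$. Thus $d\le1$, and when $d=1$ we may assume that $\chi_n$ has order two. Let $\sigma$ be the spherical summand of the principal series $I(\chi_n)$ of $\SL_2(\IQ_p)$. Counting summands shows that $\pi_p$ is induced from $\chi_1\otimes\dots\otimes\chi_{n-1}\otimes\sigma$.

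Let $N$ be the unipotent radical of the standard parabolic with Levi subgroup $\GL_1^{n-1}\times\SL_2$, and realize the induction from the opposite parabolic. The functions supported on the open cell form a $U$-stable subspace $C_c^\infty(N,\sigma)$. A form of rank at least three over $\IQ_p$ represents all square classes but at most one. So we may assume that $T=\diag(R,t)$ with $t\in\IZ_p^\times$. By Lemma \ref{lem:spherical}, $\sigma$ has a nonzero $\psi_t$-Whittaker functional $\lambda$. Then
\[
f\longmapsto\int_{U\cap N}\lambda(f(u))\,\psi_T(u)^{-1}\,du
\]
is a nonzero $\psi_T$-equivariant functional on $C_c^\infty(N,\sigma)$. It extends to $\pi_p$ by exactness of the twisted Jacquet functor.
\end{proof}

\begin{proof}[Proof of Theorem \ref{THM:Siegel}]
Let $\varphi$ be the ad\`elization of $\FF$. Its components generate a finite sum of irreducible cuspidal representations, each spherical at every prime with the Satake parameters of $\FF$. Some positive definite matrix occurs in one of these, say $\pi$. Hence $T$ occurs in $\pi_\infty$. It occurs in every $\pi_p$ by Lemma \ref{lem:tempered}, and so in $\pi$ by Theorem \ref{thm:main}. Therefore $\varphi_T\neq0$.

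Let $K$ be the standard maximal compact subgroup, so that $\Sp_{2n}(\IA)=U(\IA)M(\IQ)M(\IR)K$. By \eqref{eq:conj}, there is $\gamma\in\GL_n(\IQ)$ such that $\varphi_{T[\gamma]}$ is nonzero on $M(\IR)$. This means that $a(\FF,T[\gamma])\neq0$.
\end{proof}

\subsection{Failure in the opposite parity}

Let $\rho$ be the representation of $\PGL_2(\IA)$ attached to a newform of weight $2\kappa$. Suppose that every $\rho_p$ is a principal series $I(\mu_p,\mu_p^{-1})$ with $\mu_p$ unitary, and that
\begin{equation}\label{eq:sign}
(-1)^\kappa\prod_p\mu_p(-1)=1.
\end{equation}
We recall the following special case of \cite[Theorems 1.1 and 1.2]{IY}.

\begin{thm}[\cite{IY}]\label{thm:IY}
There are constants $C_t$, for $t\in\IQ_{>0}$, and for each $n\ge1$ an irreducible cuspidal representation $\Pi_n$ of parity $n$, generated by holomorphic forms of weight $\kappa+n/2$, with the following properties.
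\begin{enumerate}[(i)]
\item Each $\Pi_{n,p}$ is the degenerate principal series attached to $\mu_p$, and every positive definite $T\in\Sym_n(\IQ)$ occurs in it.
\item For positive definite $T$, the $T$-th Fourier coefficient of these holomorphic forms is $C_{\det T}$ times a nonzero functional on the finite part of $\Pi_n$.
\item The representation $\Pi_1$ corresponds to $\rho$ under the Shimura correspondence.
\end{enumerate}
\end{thm}

In \cite{IY}, the component $\Pi_{n,p}$ is described as the unique irreducible submodule of the degenerate principal series. This is the whole representation here, because $\mu_p$ is unitary. Write $\chi_t$ for the character of $\IQ(\sqrt t)$. By Waldspurger's theorem \cite{Wa80,Wa91}, $t$ can occur in $\Pi_1$ only if $L(\frac12,\rho\otimes\chi_t)\neq0$. By (ii), the vanishing of this central value therefore forces $C_t=0$.

\begin{proof}[Proof of Theorem \ref{THM:failure}]
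Let $\rho$ correspond, with $\kappa=1$, to the elliptic curve
\[
E:\quad y^2+y=x^3+x^2-12x-17,
\]
which has discriminant $37^3$ and $j$-invariant $2^{12}$. For $p\neq37$, the component $\rho_p$ is unramified and tempered. At $37$, the curve has reduction of type III, and inertia acts through a cyclic group of order $4$. Since $37\equiv1\pmod4$, the component $\rho_{37}$ is a unitary principal series, with $\mu_{37}$ of order $4$ on units. Since $37\not\equiv1\pmod8$, we have $\mu_{37}(-1)=-1$. Thus \eqref{eq:sign} holds.

The quadratic twist of $E$ by $61$ is
\[
61Y^2=4x^3+4x^2-48x-67,
\]
and contains the point $(4,1)$. It has reduction of type III at $37$ and of type $\mathrm I_0^*$ at $61$. At a prime $p$ of additive reduction, the torsion prime to $p$ embeds in the component group, which has exponent two in both cases. So all rational torsion points are killed by $2$, and $(4,1)$ has infinite order. By the theorem of Kolyvagin (see \cite[Corollary 14.3]{Ka}), $L(\frac12,\rho\otimes\chi_{61})=0$. Hence $C_{61}=0$.

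Now take $\pi=\Pi_n$ and $T=\diag(1,\dots,1,61)$. By (ii), the $T$-th coefficient vanishes on the holomorphic forms generating $\pi$, and so on $\pi$. By (i), $T$ occurs in every $\pi_p$. It also occurs in $\pi_\infty$, because some positive definite matrix occurs in $\pi$.
\end{proof}

\appendix

\section{Quadratic forms over rings of \texorpdfstring{$S$}{S}-integers}

In this appendix we prove the two facts about quadratic lattices used in Section \ref{sec:corank}. The ring $\OO_S$ is principal and contains $\frac12$, and all primes are primes of $\OO_S$.

\subsection{Enlarging a block}

For $j\ge2$, the group $\SL_j(\OO_S)$ surjects onto any finite product of groups $\SL_j(\OO_S/\pf)$ over distinct primes, since these are generated by elementary matrices. Hence $\OO_S^j$ contains a primitive vector with prescribed nonzero reductions at finitely many primes.

\begin{lem}\label{lem:block}
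Let $1\le k<n$, and let $T_0\in\Sym_n(\OO_S)$ be nondegenerate, of rank at least $k-1$ modulo every prime. Suppose that its leading $(k-1)$-block $R_0$ is nondegenerate, of rank at least $k-2$ modulo every prime. Then, for some $\gamma\in\GL_n(\OO_S)$, the leading $k$-block of $T_0[\gamma]$ is nondegenerate, of rank at least $k-1$ modulo every prime.
\end{lem}
\begin{proof}
Let $L=\OO_S^n$, with the form $T_0$, and let $L_0$ be spanned by the first $k-1$ basis vectors. If $\pf$ divides $\det R_0$, then $L_0/\pf L_0$ has rank $k-2$, and so contains a nondegenerate subspace $W$ of that dimension. The form on $W^\perp\subset L/\pf L$ is nonzero, so $W^\perp$ contains an anisotropic vector $x_\pf$. This vector is not in $L_0/\pf L_0$, and together they span a space of rank at least $k-1$.

Choose one further prime $\pf_0$, dividing neither $\det R_0$ nor $\det T_0$. Let $x_{\pf_0}\in L/\pf_0L$ be anisotropic and orthogonal to $L_0$. As $L/L_0$ is free of rank at least two, there is $x\in L$ with primitive image in $L/L_0$ such that $x\equiv x_\pf$ modulo $L_0+\pf L$ at all of these primes. The direct summand $L_0+\OO_Sx$ is nondegenerate modulo $\pf_0$, and has rank at least $k-1$ modulo every prime. Extend a basis of it to a basis of $L$.
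\end{proof}

\subsection{Minors of prime determinant}

The next lemma reduces to Weber's classical theorem that a primitive binary form represents primes. We include the argument over $\OO_S$.

\begin{lem}\label{lem:Weber}
Let $n\ge2$, and let $T_0\in\Sym_n(\OO_S)$ be nondegenerate, of rank at least $n-1$ modulo every prime. For infinitely many primes $\qf$, there is $\gamma\in\SL_n(\OO_S)$ such that the determinant of the leading $(n-1)$-block of $T_0[\gamma]$ generates $\qf$.
\end{lem}
\begin{proof}
The adjugate $A=\adj T_0$ is nondegenerate, and nonzero modulo every prime. The determinant in question is $A[z]$, where ${}^tz$ is the last row of $\gamma^{-1}$. Every primitive $z$ arises in this way, and $z$ is automatically primitive if $A[z]$ is prime. So it suffices to show that $A$ represents generators of infinitely many primes.

If $n\ge3$, apply Lemma \ref{lem:block} to $A$ with $k=1$ and then $k=2$. In all cases, $A$ thus represents a binary form $ax^2+2bxy+cy^2$ which is nonzero modulo every prime and has $\Delta=b^2-ac\neq0$. After a change of basis, we may assume that $a$ is nonzero and prime to $\Delta$.

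Let $\Lambda=\OO_S[t]/(t^2-\Delta)$, and let $\Lambda'$ be its normalization, so that $\Delta\Lambda'\subset\Lambda$. The module $I=\OO_Sa+\OO_S(b+t)$ is an ideal of $\Lambda$ prime to $\Delta$. Hence $I\Lambda'\cap\Lambda=I$, and $I\Lambda'$ has norm $a\OO_S$. Furthermore,
\[
N\big(ax+(b+t)y\big)=a\,(ax^2+2bxy+cy^2).
\]
We claim that there are infinitely many primes $\mathfrak P$ of $\Lambda'$, of degree one over $F$, such that $\mathfrak PI\Lambda'=\alpha\Lambda'$ with $\alpha\in\OO_S+\Delta\Lambda'$. If $\Delta$ is not a square, this follows from Dirichlet's theorem for the ray classes modulo $\Delta$ of $F(\sqrt\Delta)$. If $\Delta$ is a square, then $\Lambda'=\OO_S\times\OO_S$, and $I\Lambda'$ has a generator $(\alpha_1,\alpha_2)$ prime to $\Delta$. Dirichlet's theorem for $F$ gives prime elements $\varpi$, generating infinitely many primes, with $\varpi\alpha_1\equiv\alpha_2\pmod\Delta$. We then take $\alpha=(\varpi\alpha_1,\alpha_2)$.

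In either case $\alpha\in I\Lambda'\cap\Lambda=I$. The binary form therefore represents $N(\alpha)/a$, which generates the prime $N\mathfrak P$.
\end{proof}

\end{document}
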